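# Finite-time singularities of the skew mean curvature flow in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the skew mean curvature flow of $n$-dimensional submanifolds of $\mathbb R^{n+2}$ forms local singularities in finite time for every $n\ge2$, including surfaces in $\mathbb R^4$. Every plane and every closed oriented embedded submanifold has smooth embedded perturbations that blow up, and these can be arbitrarily small in any supercritical Sobolev norm. The singularities are branch points. The mean curvature stays bounded, the second fundamental form blows up at arbitrarily large polynomial rates, and the flow continues past the singular time. In dimension three, passing through a singularity can change the regular homotopy class.

## 1. Introduction

Let $M$ be an oriented $n$-manifold and $F:M\to\mathbb R^{n+2}$ an immersion, with induced metric $g$, second fundamental form $A$ and mean curvature vector $H$. Let $J$ be the positive rotation by $\pi/2$ in the normal planes. The skew mean curvature flow (SMCF) is $\partial_tF=JH$. Up to reparametrization, it is
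$$\mathcal R(F):=(\partial_tF)^\perp-JH=0.\tag{1}$$
Throughout, either $M$ is closed, or $M=\mathbb R^n$ and $F-E\in H^\infty=\bigcap_kH^k$ for a linear isometric embedding $E$.

### Previous results

For $n=1$, (1) is the vortex filament equation, and smooth solutions are global. For $n\ge2$, local existence is due to Song–Sun [17], Song [16] and Li [10]; Huang–Tataru [4] treat large data of low regularity. The only result on SMCF that we use is the following.

**Local theory** ([16, Theorem 1.1] for closed $M$; [10, Theorem 7.1] for $\mathbb R^n$). *Every smooth initial immersion as above generates a unique smooth solution of $\partial_tF=JH$ in the same class. Its existence time is bounded below in terms of the initial values of $\|A\|_{L^\infty}$, of $\|\nabla^lA\|_{L^2}$ for $l\le[n/2]+1$, and of the volume if $M$ is closed.*

Li [10] proved global regularity for $H^{n+4}$-small perturbations of planes when $n\ge3$. Huang–Li–Tataru [3] lowered the regularity for $n\ge4$. Ifrim–Tataru [5] proved small-data global results for general cubic quasilinear Schrödinger flows in dimensions $n\ge2$. Lai–Shao–Zhang–Zhou [9] ($n\ge5$) and Shao–Zhang–Zhou [15] ($n\ge3$) reached the critical Besov space, which corresponds to $n/2+1$ derivatives of $F$ in $L^2$.

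To our knowledge, the only known examples of blow-up in these classes are the products of round spheres of unequal dimensions, found by Khesin–Yang [6]. They require $n\ge3$. In them one radius tends to zero and the other to infinity, so the whole submanifold escapes to infinity. This left three questions open:

- Can a surface in $\mathbb R^4$ blow up?
- Can an asymptotically planar solution blow up, in any dimension?
- Can a singularity form at a finite point of space?

We answer all three affirmatively.

### Results

**Theorem 1.** *Let $n\ge2$ and $m\ge1$ be integers, and let $K\subset\mathbb R^{n-2}$ be a nonempty compact set (a point if $n=2$). Let $f:M\to\mathbb R^{n+2}$ be a smooth embedding, where $M$ is closed, or $M=\mathbb R^n$ and $f=E$ outside a compact set. Let $0\le s<n/2+1$, $0<\alpha<1$ and $\varepsilon>0$.*

*Then there are $T\in(0,\varepsilon)$, a map $F\in f+C^\infty([-T,T];H^\infty(M))$, and a compact set $S\subset M$, equal to $\{0\}\times K$ in a chart $(\zeta,y)\in\mathbb C\times\mathbb R^{n-2}$, with the following properties.*

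*(a) For $t\ne0$, $F(t)$ is an embedding isotopic to $f$, and $F$ solves (1).*

*(b) $\|F(t)-f\|_{H^s}+\|F(t)-f\|_{C^{0,\alpha}}<\varepsilon$ for all $t$.*

*(c) The mean curvature is uniformly bounded for $t\neq0$, while*
$$c|t|^{-2m}\le\max_M|A(t)|\le C|t|^{-2m}.$$

*(d) $F(0)$ is injective and fails to be an immersion exactly on $S$.*

*(e) After a parabolic rescaling and a rigid motion of $\mathbb R^{n+2}=\mathbb C^2\times\mathbb R^{n-2}$, we have, for each $y_0\in K$,*
$$F(\zeta,y,0)=(\zeta^2,0,y)+O\big(|(\zeta,y-y_0)|^5\big).$$
*Moreover, with $\mu=|t|^m$, as $t\to0^\pm$,*
$$\mu^{-2}\big(F(\mu\zeta,y_0+\mu^2y,t)-(0,0,y_0)\big)\to(\zeta^2,(\pm i)^m\zeta,y)\quad\text{in }C^\infty_{\rm loc}.$$

By uniqueness, the SMCF starting from the smooth embedding $F(-T)$ has maximal existence time exactly $T$. Thus blow-up occurs in every isotopy class of closed oriented submanifolds, in every dimension $n\ge2$. Taking $f=E$ shows that the exponent $n/2+1$ in the small-data theory cannot be lowered. Part (c) shows that $A$ cannot be replaced by $H$ in the blow-up criterion of [10, Theorem 7.1].

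**Theorem 2.** *There is a smooth map $F:S^3\times[-T,T]\to\mathbb R^5$ whose time slices are immersions, except at a single point at $t=0$, which solves (1) for $t\neq0$, and for which $F(-T)$ and $F(T)$ are not regularly homotopic.*

We make no claim that these singularities are stable, or that the continuation past $t=0$ is unique.

### Method

We let the complex parabola $(\zeta^2,\lambda\zeta)$ collapse to a double plane as $\lambda(y,t)$ passes through zero. In a suitable gauge the flow is a polynomial system, and this system has power series solutions that remain smooth when $\lambda$ vanishes. They yield an approximate solution with error $O(t^\infty)$.

The known energy estimates have growth rate $|A|^2\sim t^{-4m}$, which is too large to correct this error. We prove estimates in which $|A|^2$ is replaced by quantities that vanish for a stationary complex curve. In our construction these quantities are $O(1/t)$.

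Solving away from the singular time, starting from an accurate approximate solution, is a strategy used by Bourgain–Wang [1], Krieger–Schlag–Tataru [7] and Perelman [14]; see also [11] for Schrödinger maps. The polynomial gauge is a Euclidean version of one used for relativistic membranes [2]. For the parabolic mean curvature flow, singularities with bounded $H$ were constructed by different methods in [18, 19].

## 2. The linearized flow

Let $F$ be any smooth family of immersions. Write $\partial_tF=V+dF(X)$ with $V$ normal. For an $\mathbb R^{n+2}$-valued function $Z$, write $Z=Z^\perp+dF(Z^\top)$. Let $\nabla$ and $\Delta$ be the normal connection and its Laplacian, and let $\Delta_g$ be the scalar Laplacian. For normal fields $\eta$ put
$$\nabla_t\eta=(\partial_t\eta-X\eta)^\perp,\qquad \mathcal A\eta=\langle A_{ab},\eta\rangle A^{ab},\qquad \mathcal L=\nabla_t-J(\Delta+\mathcal A).$$
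Let $\mathcal A^\circ$ be the trace-free part of $\mathcal A$. For a complex curve in $\mathbb C^2$, the quantity $|\langle A,\nu\rangle|^2$ is independent of the unit normal $\nu$, so $\mathcal A^\circ=0$.

The operator $J$ commutes with $\nabla$ and $\nabla_t$. We use the standard variation formulas (cf. [8]). In a parametrization with $X=0$ one has $\partial_tg=-2\langle V,A\rangle$, and in any parametrization
$$\nabla_tZ^\perp=(\partial_tZ-XZ)^\perp-\nabla_{Z^\top}V,\qquad \nabla_tH=(\Delta+\mathcal A)V,\tag{2}$$
$$[\nabla_t,\Delta]\eta=\sum_{a+b+c=2}\nabla^aA*\nabla^bV*\nabla^c\eta.\tag{3}$$
Here $*$ denotes universal contractions.

**Lemma 3.**

*(i) For normal $\eta$, the normal part of $\frac d{d\epsilon}\big|_0\mathcal R(F+\epsilon\eta)$ is $\mathcal L\eta$. Also $\mathcal LV=\nabla_t\mathcal R(F)$.*

*(ii) With norms in $L^2(d\mu_g)$,*
$$\tfrac d{dt}\|\eta\|\le\sup\big(|\mathcal A^\circ|+|\mathcal R(F)||H|\big)\|\eta\|+\|\mathcal L\eta\|.$$

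*(iii) $\mathcal L(Z^\perp)=\mathcal B_F(Z)-\nabla_{Z^\top}\mathcal R(F)$, where*
$$\mathcal B_F(Z)=(\partial_tZ-XZ)^\perp-J(\Delta_gZ)^\perp+2\langle\partial_aZ,\partial_bF\rangle JA^{ab}.$$

*Proof.* For the first claim in (i), apply (2) to the variation in $\epsilon$, with $Z=\partial_t(F+\epsilon\eta)$. The second claim is immediate from (2).

For (ii), note that $J\Delta$ is skew-adjoint, that $\langle J\mathcal A\eta,\eta\rangle=\langle J\mathcal A^\circ\eta,\eta\rangle$, and that the volume form changes at the rate $-\langle V,H\rangle=-\langle\mathcal R(F),H\rangle$.

For (iii), differentiate $\nabla_aZ^\perp=(\partial_aZ)^\perp-A(\partial_a,Z^\top)$ and use the Codazzi equation. This gives
$$(\Delta+\mathcal A)Z^\perp=(\Delta_gZ)^\perp-2\langle\partial_aZ,\partial_bF\rangle A^{ab}-\nabla_{Z^\top}H.$$
Combine this with (2). ∎

## 3. From approximate to exact solutions

Fix a metric $g_0$ on $M$, Euclidean if $M=\mathbb R^n$, with connection $D$ and Sobolev norms $\|\cdot\|_k$. We write $t^{-*}$ for $Ct^{-L}$ with *some* constants $C,L$. We write $O(t^\infty)$ for a quantity bounded by $C_Lt^L$ for *every* $L$.

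**Proposition 4.** *Let $G:M\times[0,t_0]\to\mathbb R^{n+2}$ be smooth, and equal to $E$ outside a fixed compact set if $M=\mathbb R^n$. Suppose that for $t>0$:*

*(G1) the induced metric satisfies $g\ge ct^{2m}g_0$;*

*(G2) $R:=\mathcal R(G)$ and all its derivatives are $O(t^\infty)$;*

*(G3) $|\mathcal A^\circ|+|A||H|+|d\,\partial_tG|_g\le C/t$.*

*Then, for some $\tau>0$, there is a smooth normal field $\xi$ along $G$ such that $G+\xi$ solves (1) on $(0,\tau]$ and $\|\partial_t^l\xi\|_k=O(t^\infty)$ for all $k,l$.*

*Proof.* **Step 1: setup.** Let $0<t_1<\tau$, and let $\tilde F$ be the SMCF with $\tilde F(t_1)=G(t_1)$. For $t$ near $t_1$, the implicit function theorem gives diffeomorphisms $\varphi_t$ such that
$$F:=\tilde F\circ\varphi_t=G+\xi,\qquad\langle\xi,\partial_aG\rangle=0,\qquad\xi(t_1)=0,$$
with $\xi\in H^\infty$. Assume that this representation holds on $[t_1,t_2)\subset(0,\tau]$, together with
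$$\|\xi(t)\|_{C^4}\le t^N.\tag{4}$$
We choose $N\ge m+1$ large and then $\tau$ small. All constants below are independent of $t_1,t_2,\tau$, and the exponents in $t^{-*}$ are independent of $N$. Constants and exponents may depend on the number of derivatives taken. Geometric quantities without a subscript refer to $F$.

Put $v=(\xi,D\xi,D^2\xi)$. By (G1), the inverse metrics, normal projections and second fundamental forms of $F$ and $G$ differ by at most $t^{-*}|v|$. We may therefore assume that $\frac12g_G\le g\le2g_G$, that the projection from the normal plane of $G$ to that of $F$ shrinks lengths by at most a factor $2$, and that
$$|\mathcal A^\circ|+|A||H|+|d\,\partial_tG|_g+|A||U|\le C/t,\qquad U:=JH-(\partial_tG)^\perp.\tag{5}$$
For the last term we used $|U|\le|R|+t^{-*}|v|$.

We shall use Gronwall's lemma in the following form, which is uniform in $t_1$:
$$u'\le Cu/t+O(t^\infty),\quad u(t_1)=O(t_1^\infty),\quad u\geq0\quad\Longrightarrow\quad u=O(t^\infty).\tag{6}$$
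It follows by integrating $(t^{-C}u)'$.

**Step 2: counting derivatives.** An *expression of weight $k$* is a finite sum $\Phi$ of terms
$$c(x,t,v)\cdot D^{k_1}v\otimes\dots\otimes D^{k_p}v,\qquad p\ge0,\quad k_i\ge1,\quad\textstyle\sum k_i\le k,$$
where $c$ and each of its derivatives are bounded by $t^{-*}$ on $|v|\le t^{m+1}$. Weights add under products, and $D$ and $\nabla$ raise the weight by one.

Let $\Phi_0$ be the value of $\Phi$ at $\xi\equiv0$. For $k\ge1$, let $\operatorname{pr}\Phi$ be the part of $\Phi$ containing $D^{k+2}\xi$. Then
$$\|\Phi-\Phi_0-\operatorname{pr}\Phi\|_0\le t^{-*}\|\xi\|_{k+1}.\tag{7}$$
For $p=0$ this is the mean value theorem, and for $p=1$ it is immediate. For $p\ge2$, the factors carry at most $k-2$ derivatives of $Dv$ in total. The Gagliardo–Nirenberg–Moser inequality then bounds the $L^2$ norm of their product by $C\|Dv\|_{L^\infty}^{p-1}\|Dv\|_{k-2}\le C\|\xi\|_{k+1}$.

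The quantities $A$, $H$, $U$ and the Christoffel symbols of $g$ relative to $D$ have weight $0$. So does $X$, because differentiating $\langle\xi,\partial_aG\rangle=0$ in time gives
$$\langle dF(X),\partial_aG\rangle=\langle\partial_tG-JH,\partial_aG\rangle-\langle\xi,\partial_a\partial_tG\rangle.$$
In particular $X_0=X_G$. Each of these quantities is affine in $D^2\xi$, and *the coefficient of $D^2\xi$ is bounded by a constant when measured with $g$*. Indeed, $A$ and the Christoffel symbols are the normal and tangential parts of $D^2F$.

Finally, $\partial_t\xi=JH+dF(X)-\partial_tG$ has weight $0$, and its value at $\xi\equiv0$ is $-R$.

**Step 3: the $L^2$ estimate.** Expand $\mathcal R(G+\xi)=0$ and project onto the normal plane of $G$. Using Lemma 3(i) and $|\partial_t\xi|\le|R|+t^{-*}|v|$, we get
$$|\mathcal L_G\xi+R|\le t^{-*}|v|\,(|v|+|R|).$$
The Gagliardo–Nirenberg inequality gives $\|v\|_{L^4}^2\le C\|\xi\|_{C^4}\|\xi\|_0$. Hence, for $N$ large, Lemma 3(ii), (G2), (G3) and (4) show that $u=\|\xi\|_{L^2(d\mu_G)}$ satisfies the hypotheses of (6). Thus
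$$\|\xi\|_0=O(t^\infty).\tag{8}$$
The exponent $N$ is now fixed.

**Step 4: an elliptic estimate.** Fix $k=2j\ge2$. With unlabelled norms taken in $L^2(d\mu_g)$, put
$$W=\Delta^jU,\qquad Y=\big\||D^{k+2}\xi|_g\big\|.$$
We have $\|D^{k+2}\xi\|_0\le t^{-*}Y$. Interpolating with (8) shows that, for any given factor $t^{-*}$ and any $\kappa>0$,
$$t^{-*}\|\xi\|_{k+1}\le\kappa Y+O(t^\infty).\tag{9}$$

In the integral defining $Y^2$, two integrations by parts exchange a derivative on the first factor with one on the second. The error is at most $t^{-*}\|\xi\|_{k+2}\|\xi\|_{k+1}$, since at most one derivative falls on the metric. After $j+1$ such exchanges we obtain
$$Y\le2\|\operatorname{tr}_g^{j+1}D^{k+2}\xi\|+t^{-*}\|\xi\|_{k+1}.$$
Since $\xi$ is normal to $G$, so is $D^{k+2}\xi$, up to terms with at most $k+1$ derivatives of $\xi$. Moreover,
$$\operatorname{pr}W=J(\operatorname{tr}_g^{j+1}D^{k+2}\xi)^\perp,\qquad W_0=-\Delta_G^jR.$$
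By (7), (9) and the bound on the normal projection in Step 1,
$$Y\le C\|W\|+O(t^\infty).\tag{10}$$

**Step 5: the higher energy estimate.** Since $\mathcal R(F)=0$, Lemma 3 gives
$$\mathcal LU=\Theta:=-\mathcal B_F(\partial_tG).$$
This is an expression of weight $0$. Applying Lemma 3 to $G$ gives
$$\Theta_0=-\nabla^G_tR-\nabla^G_{X_G}R,$$
which is $O(t^\infty)$ in every Sobolev norm.

In $\Theta$, the derivative $D^2\xi$ enters only through $X$, the Christoffel symbols and $A$, and each of these is multiplied by $d\,\partial_tG$. By Step 2 and (5),
$$|\operatorname{pr}\Delta^j\Theta|\le Ct^{-1}|D^{k+2}\xi|_g.$$
Now
$$\mathcal LW=\Delta^j\Theta+[\nabla_t,\Delta^j]U+J[\Delta^j,\mathcal A]U.$$
By (3), the two commutator terms have the forms
$$\sum_{a+b+c=k}\nabla^aA*\nabla^bH*\nabla^cU,\qquad\sum_{a+b+c=k,\ c<k}\nabla^aA*\nabla^bA*\nabla^cU.$$
They have weight $k$, and their values at $\xi\equiv0$ are $O(t^\infty)$ because $U_0=-R$. Only terms in which one factor carries all $k$ derivatives contribute to their principal parts. These principal parts are therefore bounded by
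$$C(|A||H|+|A||U|)\,|D^{k+2}\xi|_g.$$
By (5), (7), (9) and (10),
$$\|\mathcal LW\|\le Ct^{-1}Y+t^{-*}\|\xi\|_{k+1}+O(t^\infty)\le Ct^{-1}\|W\|+O(t^\infty).$$
Lemma 3(ii), (5) and (6) give $\|W\|=O(t^\infty)$. Together with (8) and (10), this proves
$$\|\xi\|_k=O(t^\infty)\quad\text{for every }k.\tag{11}$$

**Step 6: conclusion.** By (11) and Sobolev embedding, $\|\xi\|_{C^4}\le Ct^{N+1}$. For small $\tau$ this improves (4) by a factor $2$.

On $[t_1,t_2)$, the fields $\xi$, $\partial_t\xi$ and $X$ are bounded in every $H^k$. So $F$ and $\varphi_t$ extend smoothly to $t_2$, and $\tilde F$ extends beyond $t_2$ by the local theory. The implicit function theorem extends the normal graph representation. By continuity, (11) holds on all of $[t_1,\tau]$, uniformly in $t_1$.

Let $t_1\to0$. By Arzelà–Ascoli, a subsequence converges locally smoothly to a solution on $M\times(0,\tau]$ satisfying (11). The bounds for $\partial_t^l\xi$ follow inductively from (G2) and the formula for $\partial_t\xi$ in Step 2. ∎

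## 4. The local model

Use coordinates $(\zeta,y)\in\mathbb C\times\mathbb R^{n-2}$ and put $r=|\zeta|^2$. We write $O(|\zeta|^\infty)$ for a function, smooth for $\zeta\ne0$, which together with each of its derivatives in $(\zeta,y,t)$ is $O(|\zeta|^L)$ for every $L$, locally uniformly in $(y,t)$. Such a function extends smoothly by zero to $\zeta=0$.

**Lemma 5.** *Let $\lambda(y,t)$ be a smooth complex-valued function. For $(y,t)$ in a bounded region and small $r$, there is a smooth function $h(r,y,t)$ with Taylor series $\sum h_k(y,t)r^k$ and $h_0=\lambda$, such that*
$$P(\zeta,y,t)=(\zeta^2,\ \zeta h(|\zeta|^2,y,t),\ y)\tag{12}$$
*satisfies $\mathcal R(P)=O(|\zeta|^\infty)$.*

*Each $h_k$ is a universal polynomial in $\lambda,\bar\lambda$ and their derivatives. Each of its monomials has odd degree $q$. If the monomial contains $a$ time derivatives and $b$ derivatives in $y$ in total, then*
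$$4a+2b=q+2k-1.\tag{13}$$
*The linear part of $h_k$ is zero for odd $k$, and equals $(-i\partial_t-\Delta_y)^l\lambda/(2l+1)!$ for $k=2l$.*

*Proof.* **A polynomial system.** Write $\zeta=e^{\sigma+i\theta}$. In this proof, tensor indices $a,b$ range over $(\theta,y_1,\dots,y_{n-2})$, and subscripts on $G$ denote derivatives. Let $\gamma_{ab}=\langle G_a,G_b\rangle$, and let $c^{ab}$ be its cofactor matrix. Define the vector $\mathcal N$ by
$$\langle\mathcal N,Z\rangle=\det(G_\sigma,G_\theta,G_{y_1},\dots,G_{y_{n-2}},G_t,Z).$$
Consider the system
$$G_{\sigma\sigma}+\partial_a(c^{ab}G_b)+\mathcal N=0,\tag{14}$$
$$\kappa:=\tfrac12(|G_\sigma|^2-\det\gamma)=0,\qquad\kappa_a:=\langle G_\sigma,G_a\rangle=0.\tag{15}$$
For an immersion satisfying (15), we have $g=(\det\gamma)\,d\sigma^2+\gamma$. The left side of (14) is then $\sqrt{\det g}\,(H+JG_t^\perp)$. So (14) and (15) imply (1).

**Solving (14).** We work with formal series in $\zeta,\bar\zeta$ that are equivariant for the actions $\zeta\mapsto e^{i\theta}\zeta$ and $(z,w,y)\mapsto(e^{2i\theta}z,e^{i\theta}w,y)$. We seek
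$$G=(0,0,y)+u,\qquad u=(\zeta^2\beta_2,\ \zeta\beta_1,\ \beta_0),$$
where $\beta_2,\beta_1,\beta_0$ are series in $r$ with constant terms $1,\lambda,0$ respectively. Equation (14) reads
$$u_{\sigma\sigma}+u_{\theta\theta}=Q(u),$$
where $Q$ is a polynomial in derivatives of $u$ with respect to $\sigma,\theta,y,t$. It has two properties.

First, $Q(u)$ is $r$ times an equivariant series. Indeed, $c^{\theta\theta}-1$ and the other $c^{ab}$ are rotation invariant and vanish at $\zeta=0$, and $G_\sigma\wedge G_\theta=r\,G_{\operatorname{Re}\zeta}\wedge G_{\operatorname{Im}\zeta}$.

Second, $Q$ has no constant or linear terms in $u$. This follows because $\partial_\theta c^{ab}=0$, $c^{\theta\theta}-1$ vanishes at $u=0$, $c^{\theta y_j}$ is linear in $u_\theta$, $c^{y_jy_l}$ is quadratic in $u_\theta$, and $\mathcal N$ contains both $u_\sigma$ and $u_\theta$.

By the second property, the part of $Q(u)$ of degree $d$ in $(\zeta,\bar\zeta)$ depends only on the parts of $u$ of degree less than $d$. Also
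$$(\partial_\sigma^2+\partial_\theta^2)(\zeta^\omega r^k)=4k(k+\omega)\,\zeta^\omega r^k\qquad(\omega=0,1,2).$$
By the first property, only $k\ge1$ occurs in $Q(u)$. So (14) has a unique formal solution of the required form, and its coefficients are polynomials in $\lambda,\bar\lambda$ and their derivatives.

**The constraints.** Pairing (14) with $G_\sigma$ and with $G_a$ gives
$$\partial_\sigma\kappa=-\partial_a(c^{ab}\kappa_b),\qquad\partial_\sigma\kappa_a=\partial_a\kappa.$$
The series $\kappa,\kappa_a$ are rotation invariant and $O(r)$. On such series, $\partial_\theta=0$ and $\partial_\sigma=2r\partial_r$. Suppose they are all $O(r^k)$ with $k\ge1$. Since $c^{y_jb}=O(r)$, the first equation gives $\kappa=O(r^{k+1})$. The second then gives $\kappa_a=O(r^{k+1})$. So (15) holds formally.

**Summation.** By Borel's lemma, choose smooth functions $\beta_\omega$ with these Taylor series. The change of variables $(\zeta,y)\mapsto(\zeta\sqrt{\beta_2},\,y+\beta_0)$ is a diffeomorphism near $\zeta=0$ and brings $G$ to the form (12). The errors in (14) and (15) are $O(|\zeta|^\infty)$, while the metric of (12) is at least $c|\zeta|^2$ times the Euclidean metric. Hence $\mathcal R(P)=O(|\zeta|^\infty)$. Formally inverting the change of variables shows that the $h_k$ are again differential polynomials.

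**Structure of the coefficients.** The formal construction commutes with the rotation $w\mapsto-w$, which sends $\lambda$ to $-\lambda$. So $h$ is odd in $\lambda$, while $\beta_2$ and $\beta_0$ are even. It also commutes with the scaling $G\mapsto\mu^{-2}G(\mu\zeta,\mu^2y,\mu^4t)$, which gives (13).

For $\lambda=0$ the solution is $(\zeta^2,0,y)$. Linearizing (14) there in the component $w$ gives
$$w_{\sigma\sigma}+w_{\theta\theta}+4r^2(\Delta_y+i\partial_t)w=0.$$
Thus the linear part of $h$ solves $h_{rr}+\frac2rh_r+(\Delta_y+i\partial_t)h=0$, which proves the last assertion. ∎

Choose a smooth real function $\psi$ on $\mathbb R^{n-2}$ whose zero set is $K$. Set
$$\phi=\psi^4,\qquad p=\phi(y)+it,\qquad\lambda=p^m,\qquad\delta=|p|,\qquad\rho=|\zeta|+\delta^m.$$
For $n=2$ this means $\phi=0$. For Theorem 2 we shall instead take $n=3$, $K=\{0\}$ and $\phi=y^5$. In both cases $\delta\ge|t|$. We work in a sufficiently small neighbourhood of $\{\zeta=0,\ y\in K,\ t=0\}$.

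**Lemma 6.** *For $t\ne0$, the map $P$ satisfies*
$$g\asymp\rho^2|d\zeta|^2+|dy|^2,\qquad|A|\le C\rho^{-2},\tag{16}$$
$$|\mathcal A^\circ|+|A||H|+|d\,\partial_tP|_g\le C/\delta.\tag{17}$$
*If $\phi=\psi^4$, then $|h|\asymp(\delta+r^2)^m$ for $r\geq0$, including at $t=0$, and $h$ has a smooth logarithm away from $\{\delta=r=0\}$.*

*Proof.* **Coefficient bounds.** For both choices of $\phi$ we have $|D^b\phi|\le C\delta^{1-b/4}$. Hence $|\partial_t^aD_y^b\lambda|\le C\delta^{m-a-b/4}$. By (13), a monomial of $h_k$ is bounded by
$$C\delta^{mq-a-b/4}=C\delta^{\,m-k/2+(q-1)(m-1/4)+b/4}.\tag{18}$$
Since $h_1$ has no linear part, $|h_1|\le C\delta^{3m-1}$. Also $|h_2|\le C\delta^{m-1}$. Taylor's theorem in $r$ now gives
$$|h_r|+r|h_{rr}|\le C\rho^3/\delta,\qquad|h_t|\le C\rho/\delta,\qquad|D_yh|\le C\rho\,\delta^{-1/2}.\tag{19}$$

**The metric and the velocity.** We have
$$dP(\dot\zeta,\dot y)=(2\zeta\dot\zeta,\ \lambda\dot\zeta,\ \dot y)+O(r|\dot\zeta|+|\zeta||\dot y|).\tag{20}$$
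Since $D^2P$ is bounded, this proves (16).

Since $\partial_tP=(0,\zeta h_t,0)$, (19) gives $|d\,\partial_tP|_g\le C/\delta$. It also gives $|H|\le|\partial_tP|+|\mathcal R(P)|\le C\rho^2/\delta$, so $|A||H|\le C/\delta$.

**The bound for $\mathcal A^\circ$ on a slice.** Fix $y$ and $t$, and consider the surface $\hat P(\zeta)=(\zeta^2,\zeta h)$ in $\mathbb C^2$. We mark its geometric quantities with hats. It differs from the complex curve $(\zeta^2,\lambda\zeta)$ by $e=(0,\zeta(h-\lambda))$. By (19),
$$\rho^{-1}|D_\zeta e|+|D_\zeta^2e|\le C\rho^4/\delta.$$
Now $\rho^4\hat{\mathcal A}^\circ$, extended by zero on tangent vectors, is a fixed smooth function of the pair $(\rho^{-1}D\hat P,D^2\hat P)$. This function vanishes at the corresponding pair for the complex curve. Since also $|D_\zeta e|\le Cr\ll\rho$, the segment between the two pairs stays in a fixed compact set on which the first entry is injective. Therefore $|\hat{\mathcal A}^\circ|\le C/\delta$.

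**The bound for $\mathcal A^\circ$ on $P$.** Write $\partial_{y_j}\hat P=d\hat P(X_j)+n_j$, with $n_j$ normal to the slice. In Euclidean norms,
$$|X_j|\le C|D_yh|,\qquad|n_j|\le C\rho^2\delta^{-1/2}.$$
The vectors $u_j=\partial_{y_j}-X_j$ are $g$-orthogonal to the slice, and their Gram matrix is at least the identity. For any $g$-unit vector $u$ tangent to the slice,
$$|D^2P(u,u_j)|\le C\rho^{-1}(|D_yh|+r)\le C\delta^{-1/2},\qquad|D^2P(u_j,u_l)|\le C.$$
Every normal direction of $P$ is represented by $\nu=(\hat\nu,(-\langle\hat\nu,n_j\rangle)_j)$, where $\hat\nu$ is a unit normal of the slice. We have $1\le|\nu|^2\le1+C\rho^4/\delta$. Since $D^2P$ takes values in $\mathbb C^2\times\{0\}$,
$$|\langle A,\nu\rangle|^2=|\langle\hat A,\hat\nu\rangle|^2+O(1/\delta)=\tfrac12|\hat A|^2+O(1/\delta).$$
As $|\hat A|^2\le C\rho^{-4}$, dividing by $|\nu|^2$ changes this by $O(1/\delta)$. So the quadratic form of $\mathcal A$ is constant on unit normals up to $O(1/\delta)$. This proves (17).

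**Nonvanishing of $h$.** By Lemma 5 and (18),
$$h=\Pi+O\big((\delta+r^2)^{m+1/4}\big),\qquad\Pi=\sum_{l=0}^m\frac{m!\;p^{m-l}r^{2l}}{(m-l)!\,(2l+1)!}.$$
The Hermite polynomial of degree $2m+1$ is a constant multiple of
$$\sum_{l=0}^m\frac{(-1)^{m-l}(2x)^{2l+1}}{(m-l)!\,(2l+1)!}.$$
Its zeros $0,\pm x_1,\dots,\pm x_m$ are real and simple. Hence
$$\Pi=\prod_{j=1}^m\Big(p+\frac{r^2}{4x_j^2}\Big).$$
If $\phi\ge0$, each factor lies in the closed right half-plane and has modulus comparable to $\delta+r^2$. So $h/\Pi$ is close to $1$, and both assertions follow. ∎

## 5. Proof of Theorem 1

### Step 1: placing the model in a plane

Let $S=\{0\}\times K$ and $\Omega=\{|\zeta|<1,\ \operatorname{dist}(y,K)<1\}$, and restrict to small $|t|$. Choose a cutoff $0\le\chi_1(r,y)\le1$ equal to $1$ near $S$, with compact support in the part of $\Omega$ where Lemma 6 holds and $|h|\le1$. Choose $\chi_2\in C_c^\infty(\mathbb R^n)$ equal to $1$ on $\Omega$. Redefine
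$$P=(\chi_2\zeta^2,\ \zeta\tilde h,\ y),\qquad\tilde h=\exp(\chi_1\log h),\tag{21}$$
where $\tilde h=h$ near $S$. This smooth map agrees with (12) near $S$, and with the plane $E_0=(0,\zeta,y)$ outside a compact set.

Each $P(t)$ is injective. Indeed, suppose that $(\zeta,y)$ and $(\zeta',y)$ have the same image. If one of them lies outside $\Omega$, the second component gives $\zeta=\zeta'$, because $|\tilde h|\le1$ everywhere and $\tilde h=1$ outside $\Omega$. If both lie in $\Omega$, the first component gives $\zeta'=\pm\zeta$. The second then gives $\zeta'=\zeta$, since $\tilde h\ne0$ for $\zeta\ne0$.

The map $P(t)$ is also an immersion, except on $S$ at $t=0$. In $\Omega\cap\{\zeta\neq0\}$ this follows from the first and third components. Elsewhere it follows from the second and third.

For $t\ne0$, the same arguments apply with $\vartheta\chi_1$ in place of $\chi_1$, for $0\le\vartheta\le1$. Decreasing first $\chi_1$ and then $\chi_2$ to zero gives a compactly supported isotopy from $P(t)$ to $E_0$.

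### Step 2: placing the model in $f$

Write $f$ near a point as a graph over its tangent plane. Cut off the graph function in a small ball, so that $f$ contains a flat disc. As the radius tends to zero, this change tends to zero in $C^1\cap H^s$, so it preserves embeddedness and the isotopy class.

After a rigid motion, the oriented disc is parametrized by $E_0(x)$. For small $\ell>0$, replace it by $\ell P(x/\ell,t/\ell^2)$. This change and the isotopy of Step 1 take place in an ambient ball that meets the submanifold only in the flat disc. The change is $O(\ell^{1+n/2-s})$ in $H^s$ and $O(\ell^{1-\alpha})$ in $C^{0,\alpha}$.

We obtain a family on $M$, again called $P$, with
$$\|P(0)-f\|_{H^s}+\|P(0)-f\|_{C^{0,\alpha}}<\varepsilon/2.\tag{22}$$
Fix $\ell$. By the scaling invariance of (1), we may carry out the rest of the construction with $\ell=1$.

### Step 3: removing the error to infinite order in time

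We construct smooth maps $B_k:M\to\mathbb R^{n+2}$, supported in a fixed compact set and $O(|\zeta|^\infty)$ in a fixed neighbourhood of $S$, such that $G_k=P+\sum_{j=1}^kt^jB_j$ satisfies
$$\mathcal R(G_k)=t^kR_k+O(t^{k+1})\quad\text{locally on }M\setminus S$$
for some $R_k$. The case $k=0$ is trivial.

Suppose $G_k$ is given. The field $R_k$ is normal to $P(0)$, so setting $B_{k+1}=-R_k/(k+1)$ cancels it. Near $S$ we have $G_k-P=O(|\zeta|^\infty)$, and the metric degenerates at most like $|\zeta|^2$. Hence $\mathcal R(G_k)=O(|\zeta|^\infty)$ by Lemma 5. So $B_{k+1}$ is $O(|\zeta|^\infty)$ and extends smoothly across $S$. The support condition persists because planes are stationary.

By Borel's lemma, for a cutoff $\chi$ equal to $1$ near $0$ and rapidly decreasing $\epsilon_j$, the series
$$B=\sum_{j\ge1}\chi(t/\epsilon_j)\,t^jB_j$$
converges in $C^\infty$. Near $S$ it satisfies $B=O(|\zeta|^\infty)$. Put $G=P+B$.

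As before, $\mathcal R(G)=O(|\zeta|^\infty)$ near $S$, so it extends smoothly across $S\times\{0\}$. All its time derivatives at $t=0$ vanish on the dense set $M\setminus S$, and hence everywhere. This proves (G2).

Near $S$, adding $B$ changes the quantities in (16) and (17) by $O(|\zeta|^\infty)$. Away from $S$, the family $G$ is smooth and uniformly immersed for small $|t|$. Since $\delta\ge|t|$ and $\rho\ge|t|^m$, conditions (G1) and (G3) hold.

### Step 4: the exact solution

Apply Proposition 4 for $t>0$. For $t<0$, apply it after reversing both time and the orientation of $M$. The two corrections vanish to infinite order at $t=0$. We obtain a smooth map
$$F=P+B+\xi\quad\text{on }M\times[-T,T],$$
which solves (1) for $t\ne0$ and satisfies $F(0)=P(0)$. This gives (d), and (22) gives (b) for small $T$.

Since $F$ is smooth, $|H|=|(\partial_tF)^\perp|$ is bounded. The upper bound for $|A|$ follows from (16). At a point of $S$, the vector $\partial_{\operatorname{Re}\zeta}G=(0,\lambda,0)$ has length $|t|^m$, and $\partial^2_{\operatorname{Re}\zeta}G=(2,0,0)$ is normal. So $|A_G|\ge2|t|^{-2m}$ there. Adding $\xi$ changes this by $O(|t|^\infty)$, which proves (c).

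The first assertion of (e) follows from $|h|\le C(\psi^4+r^2)^m$ at $t=0$. The second follows from the smoothness of $h$, the identity $h(0,y_0,t)=(it)^m$, and the infinite-order vanishing of $B$ and $\xi$.

### Step 5: embeddedness

We show that $F^\vartheta=P+\vartheta(B+\xi)$ is an embedding for all $\vartheta\in[0,1]$ and all small $t\ne0$. Together with Steps 1 and 2, this proves (a).

Let $x=(\zeta,y)$ and $x'=(\zeta',y')$ be near a point of $S$, with $|\zeta'|\le|\zeta|$. We have
$$\zeta h(x)-\zeta'h(x')=(\zeta-\zeta')h(x)+\zeta'\big(h(x)-h(x')\big),$$
$$|h(x)-h(x')|\le C\big(|\zeta^2-\zeta'^2|+|y-y'|\big).$$
Therefore, by Lemma 6,
$$|P(x)-P(x')|\ge c\,|h(x)|\,|x-x'|\ge c\,(|t|+|\zeta|^4)^m|x-x'|.$$
On the other hand,
$$|(B+\xi)(x)-(B+\xi)(x')|\le C(|t|+|\zeta|^4)^{m+1}|x-x'|.$$
So each point of $S$ has a fixed neighbourhood on which $F^\vartheta(t)$ is an injective immersion for all small $t\ne0$. The same holds at every other point, and near infinity if $M=\mathbb R^n$, because $F^\vartheta(t)\to P(0)$ uniformly in $C^1$.

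Suppose there were double points at times tending to $0$. Since $P(0)$ is injective and proper, along a subsequence the two preimages would either converge to the same point or both tend to infinity. Either case contradicts the local injectivity just proved. ∎

## 6. Proof of Theorem 2

Take $n=3$, $m=1$ and $\lambda=y^5+it$. Choose a smooth function $\tilde h(r,y,t)$, for small $|t|$, such that:

- $\tilde h=h$ near $r=y=0$;
- $\tilde h=1$ outside a compact subset of $\Omega$;
- $\tilde h(0,y,t)\ne0$ for $(y,t)\ne(0,0)$.

Such a choice exists at $t=0$ because $\mathbb C\setminus\{0\}$ is connected. It extends to small $t$ by adding a cutoff multiple of $h(t)-h(0)$.

The map $(\chi_2\zeta^2,\zeta\tilde h,y)$ is then an immersion except at the origin at $t=0$. Insert it into an embedded $S^3\subset\mathbb R^5$. The construction of $B$ and $\xi$ in Section 5 uses only Lemma 5, (16) and (17). It therefore gives a smooth family $F$ that solves (1) for $t\neq0$ and has a single singular point.

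Trivialize $TS^3$ by a frame that equals the coordinate frame near the singular point. Away from that point, $dF$ maps $S^3\times[-T,T]$ into the space $\mathcal V\simeq SO(5)/SO(2)$ of injective $5\times3$ matrices. This space is simply connected, and $\pi_3(\mathcal V)\cong\pi_3(SO(5))\cong\mathbb Z$. The classes of $dF(T)$ and $dF(-T)$ differ by the class of $dF$ on a small spacetime sphere around the singular point.

By (20) and the infinite-order vanishing of $B$ and $\xi$, on this sphere $dF$ is linearly homotopic, within $\mathcal V$, to
$$(\dot\zeta,\dot y)\mapsto\big(2\zeta\dot\zeta,\ (y^5+it)\dot\zeta,\ \dot y\big).$$
The map $(\zeta,y,t)\mapsto(2\zeta,y^5+it)$ has local degree $\pm1$. So, up to sign, the class is that of
$$SU(2)\hookrightarrow SO(5)\to SO(5)/SO(2).$$
The standard inclusion $SU(2)\subset SO(5)$ generates $\pi_3(SO(5))$. (The same generator arises from the complex Whitney umbrella; compare [12, 13].) Hence $dF(T)$ and $dF(-T)$ are not homotopic, and the two immersions are not regularly homotopic. ∎
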